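\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem*{MThm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbb W}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\ii}{\mathrm i}
\newcommand{\al}{\alpha}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\epsilon}
\newcommand{\ox}{\otimes}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title{Tensor products of positive representations of split real quantum groups}
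\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Frenkel and Ip that the positive representations of $\cU_q(\g_\R)$ are closed under tensor product, for every simple Lie algebra $\g$. This was known in type $A$. The decomposition is a direct integral over the open Weyl chamber, with Lebesgue measure and an explicit multiplicity space. We also obtain a Peter--Weyl decomposition of the regular representation in Gauss--Lusztig coordinates. The intertwiner is an infinite product of quantum dilogarithms, which we show to be unitary by scattering theory.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The finite-dimensional representations of a quantum group form a tensor category, and most of their applications rest on this fact. For the split real form $\cU_q(\g_\R)$, with $|q|=1$, the natural representations are infinite-dimensional and the generators are unbounded. Decomposing a tensor product is then a problem of spectral theory.

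\subsection{Positive representations}
Let $\g$ be simple of rank $r$, let $N$ be the length of the longest Weyl group element $w_0$, and let $q=e^{\pi\ii b^2}$. Write $\h$ for the real span of the roots and $\cC\subset\h$ for the open dominant chamber. The main theorem of Ip \cite{Ip1} constructs, for simply-laced $\g$, representations $\cP_\lambda$ on $L^2(\R^N)$, $\lambda\in\h$, in which the rescaled generators $e_i,f_i,K_i$ are positive self-adjoint operators. Suitable powers of these operators generate the other half of the modular double. Type $A$ is treated in \cite{FI} and the remaining types in \cite{Ip2}. We use the coproduct
\begin{equation}\label{coprod}
\Delta e_i=1\ox e_i+e_i\ox K_i,\qquad \Delta f_i=K_i^{-1}\ox f_i+f_i\ox1,\qquad \Delta K_i=K_i\ox K_i.
\end{equation}
Frenkel and Ip conjectured that this family is closed under tensor product; see \cite{FI} and \cite[Conjecture 1.7]{Ip1}. A Peter--Weyl theorem is proposed in \cite[Conjecture 1.6]{Ip1}.

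\subsection{Main results}
An equivalence of representations will mean a unitary that intertwines the self-adjoint operators $e_i,f_i,K_i$. It then intertwines all their powers, and hence the modular double.

\begin{MThm}
Let $\g$ be any simple Lie algebra and let $b>0$. For all $\lambda,\mu\in\h$,
\[
\cP_\lambda\ox\cP_\mu\simeq\int^\oplus_{\cC}\cP_\nu\ox L^2(\R^{N-r})\,d\nu ,
\]
where $d\nu$ is Lebesgue measure and $\cU_q(\g_\R)$ acts trivially on $L^2(\R^{N-r})$.
\end{MThm}

We deduce this from a result on induction from the Borel subalgebra. The inducing representations are those in which the $f_i$ act through Feigin's homomorphism for an arbitrary word (Definition \ref{ind}).

\begin{Thm}\label{ThmInd}
Let $\cV$ be such a representation, for a word that contains every simple root, with $K_i=e^{-(\La,\al_i)}$. Write the spectral decomposition of $\La$ as $\cV=L^2(\h)\ox\mathcal K$. Then the induced representation is equivalent to $\int_\cC^\oplus\cP_\nu\ox\mathcal K\,d\nu$.
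\end{Thm}

For a Coxeter word and $\cV=L^2(\h)$ this is a multiplicity-free Plancherel theorem of Whittaker type. Another special case concerns the two regular actions, quantized in Gauss--Lusztig coordinates (Definition \ref{regular}).

\begin{Thm}\label{ThmPW}
Under the two regular actions, $L^2(G_q^+)\simeq\int^\oplus_\cC\cP_\nu\ox\cP_\nu\,d\nu$.
\end{Thm}

In types $A,D,E$ the proofs use only standard operator theory and standard properties of the quantum dilogarithm. In the other types one proposition is deduced from four known results on cluster varieties, stated in Section \ref{sec:nsl}.

\subsection{Earlier work and the method}
Ponsot and Teschner \cite{PT} proved the Main Theorem for $\mathfrak{sl}_2$. Schrader and Shapiro \cite{SS1,SS2} proved it in type $A_n$, by reducing the Casimir operators to Coxeter--Toda Hamiltonians and showing that explicit eigenfunctions are complete. Ip and Tan \cite{IT} record the problem as open in all other types. The Peter--Weyl theorem in rank one is due to Ip \cite{Ip4}, and a type $A$ version is anticipated in \cite{SS1}.

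We use neither Casimir operators nor eigenfunctions. An induced representation commutes with a unitary that plays the role of a Dehn twist, as in Kashaev's work in rank one \cite{Ka}. We regard this unitary as one time step of a system of particles with repulsive forces. Its wave operator removes the inducing terms from the $f_i$, and the problem becomes one of asymptotic completeness. The positive commutator for repulsive forces goes back to Lavine \cite{La}, and our propagation observable is the one of Graf \cite{Gr} and Derezi\'nski--G\'erard \cite{DG}. The algebraic tools also have earlier sources. The product $\W$ of Section \ref{sec:chains} is Berenstein's group-like element \cite{Be}, in the form used in \cite{Ip3,DJM}. The twist $V$ is the maximal green sequence of Shen and Weng \cite{SW}. Form sums are used in this subject in \cite{DSSV,DJM}.

Two questions are not treated here. We neither use nor prove strong irreducibility of $\cP_\nu$, which is established in type $A$ in \cite{IT}. We also do not identify our model of $L^2(G_q^+)$ with the GNS space of the Haar weights of \cite{DSSV,DJM}.

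\subsection{Organization of the paper}
Section \ref{sec:prelim} fixes notation and recalls the quantum dilogarithm. Section \ref{sec:chains} studies Feigin sums under changes of reduced word. Section \ref{sec:ind} writes a tensor product as an induced representation. Section \ref{sec:dehn} constructs the Dehn twist, and Section \ref{sec:scat} proves asymptotic completeness. The main results are proved in Section \ref{sec:main}. Section \ref{sec:nsl} supplies the input for the non-simply-laced types.

\section{Notation and the quantum dilogarithm}\label{sec:prelim}

Normalize the inner product on $\h$ so that long roots have square length $2$. Put $d_i=(\al_i,\al_i)/2$, $b_i=\sqrt{d_i}\,b$ and $\hbar=\pi b^2$. Let $\rho$ be half the sum of the positive roots, and define $i^*$ by $\al_{i^*}=-w_0\al_i$. For $\xi\in\h$, or for an $\h$-valued operator $\xi$, write $\xi_i=(\xi,\al_i)$.

For self-adjoint $x,y$ we write $\{x,y\}=c$ if $[x,y]=\ii\hbar c$ holds in the integrated (Weyl) form. Formally this says $e^xe^y=q^ce^ye^x$. Commutation always means strong commutation. A sum of positive operators, as in \eqref{coprod}, always means the \emph{form sum}. It is associative, commutative, compatible with unitary conjugation, and dominates each summand.

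Let $g(z)=g_{b_i}(e^z)$, where $g_b$ is the quantum dilogarithm in the normalization of \cite[Section 4]{Ip1}. We omit the index $i$, since every argument of $g$ will carry a label $i$. Put $h=\hbar d_i$. The following properties are standard \cite{FKV,Wo,FG2}.

\begin{Lem}\label{dilog}
\begin{enumerate}
\item[(a)] On $\R$ we have $g=e^{\ii\theta}$ with $\theta$ real and $\theta(-\infty)=0$. The function $\phi=2h\theta'$ is positive and increasing, decays exponentially at $-\infty$, and satisfies $\phi(z)-\phi(-z)=z$.
\item[(b)] $g$ is holomorphic and has no zeros in $|\operatorname{Im}z|<\pi+h$. On closed substrips $|g(t+\ii s)|\asymp(1+e^t)^{-s/2h}$, and $|g(t+\ii h)|^{-2}=1+e^t$.
\item[(c)] If $\{x,z\}=2d_i$, then $g(z)g(x)g(z)^*=g(x)g(x+z)$.
\end{enumerate}
\end{Lem}

\begin{Lem}\label{conj}
If $\{x,z\}=c$, then
\begin{equation}\label{kick}
g(z)\,x\,g(z)^*=x+\tfrac{c}{2d_i}\,\phi(z).
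\end{equation}
If $c=2d_i$, then $g(z)e^xg(z)^*=e^x+e^{x+z}$. If $c=-2d_i$, then $g(z)^*e^xg(z)=e^x+e^{x+z}$.
\end{Lem}
\begin{proof}
Realize $z$ as multiplication by $t$ and $x$ as $\ii\hbar c\,\partial_t$. This gives \eqref{kick}. Let $c=2d_i$. A vector $\psi$ is in the domain of $e^{x/2}$ if and only if it extends holomorphically to $0<s<h$ with $\sup_s\|\psi(\cdot+\ii s)\|<\infty$. For $e^{(x+z)/2}$ the criterion is the same with the weight $e^{st/2h}$. By Lemma \ref{dilog}(b), both hold exactly when $g^{-1}\psi$ is in the domain of $e^{x/2}$. In that case $\|e^{x/2}g^{-1}\psi\|^2=\int(1+e^t)|\psi(t+\ii h)|^2dt$, which is the form of $e^x+e^{x+z}$. Complex conjugation gives the case $c=-2d_i$.
\end{proof}

On $L^2(\R^n)$, a \emph{form} is a real affine combination of position and momentum operators. Let $\cE$ consist of the vectors that lie in the domain of $e^\ell$ for all sufficiently small forms $\ell$. It is a dense subspace of the Schwartz space. Both spaces are invariant under $g(\ell)^{\pm1}$ for every form $\ell$, as one sees from Lemma \ref{dilog}(b) by taking $\ell$ as a position operator. The letters of our chains and the logarithms of the generators will all be conjugates of forms by finite products of such unitaries. So they preserve $\cE$, and every vector in $\cE$ is in the domain of their small exponentials. Linear identities among them are read on $\cE$.

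\section{Chains and changes of words}\label{sec:chains}

\begin{Def}
A \emph{chain} with word $(i_1,\dots,i_m)$ is a sequence $x=(x_1,\dots,x_m)$ of self-adjoint operators, the \emph{letters}, such that $\{x_k,x_l\}=(\al_{i_k},\al_{i_l})$ for $k<l$. We call $i_k$ the \emph{label} of $x_k$. The \emph{Feigin sums} are $F_i(x)=\sum_{k:\,i_k=i}e^{x_k}$. A \emph{difference} is an operator $x_l-x_k$ with $i_k=i_l$. For $\h$-valued $\xi$ we write $x+\xi=(x_k+\xi_{i_k})_k$.
\end{Def}

A difference $x_l-x_k$, $k<l$, commutes with every letter outside the interval $[k,l]$. Let $x_1,x_2,\dots$ be the letters with label $i$. Then $\Ad g(x_2-x_1)$ sends $e^{x_1}$ to $e^{x_1}+e^{x_2}$ and fixes $x_3,x_4,\dots$. By induction $\log F_i(x)$ is the conjugate of $x_1$ by a product of dilogarithms of combinations of differences. By Lemma \ref{dilog}(c),
\begin{equation}\label{exp}
g(\log F_i(x))=g(x_1)g(x_2)\cdots.
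\end{equation}

In a product over pairs $(k,l)$, we always place $(k,l)$ to the left of $(k',l')$ when $k\le k'$ and $l\le l'$. The remaining pairs of factors will commute.

\begin{Lem}\label{W}
Let $x,y$ be chains with labels $i_k$, $j_l$, and suppose $\{x_k,y_l\}=t(\al_{i_k},\al_{j_l})$ for a fixed $t\in\R$. Then
\[
\W(x,y):=\prod_{i_k=j_l}g(x_k+y_l)=\prod_kg\bigl(x_k+\log F_{i_k}(y)\bigr)=\prod_lg\bigl(\log F_{j_l}(x)+y_l\bigr).
\]
In particular $\W(x,y)$ is unchanged if one of the chains is replaced by another with the same Feigin sums.
\end{Lem}
\begin{proof}
The bracket of $x_k+y_l$ and $x_{k'}+y_{l'}$ is $\{x_k,x_{k'}\}+\{y_l,y_{l'}\}$. It vanishes if $k<k'$ and $l>l'$. So we may group the factors by $k$ or by $l$, and apply \eqref{exp}.
\end{proof}

\begin{Def}
Put $V(x)=\prod_{k<l,\ i_k=i_l}g(x_l-x_k)$. The \emph{twists} of $x$ are the chains
\[
x^\vee=V(x)(-x)V(x)^*,\qquad {}^\vee x=V(-x)^*(-x)V(-x).
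\]
These two operations are mutually inverse. Put $R_i(x)=F_i(x^\vee)$ and $L_i(x)=F_i({}^\vee x)$. For a reduced word put $\beta_k=s_{i_1}\cdots s_{i_{k-1}}\al_{i_k}$ and $D(x)=\sum_kx_k\beta_k^\vee$.
\end{Def}

Reversing a chain and passing to the conjugate Hilbert space gives a chain, its \emph{mirror image}. This interchanges $R_i$ and $L_i$. We will use the telescoping identity
\begin{equation}\label{tele}
\xi_{i_k}\beta_k^\vee=s_{i_1}\cdots s_{i_{k-1}}\xi-s_{i_1}\cdots s_{i_k}\xi\qquad(\xi\in\h).
\end{equation}

A braid relation applied to a block of consecutive labels lifts to a \emph{move} $x\mapsto\hat x$. Letters outside the block do not change. Two letters with orthogonal labels are simply exchanged. A block $(x_1,x_2,x_3)$ with word $(i,j,i)$ has $z=x_3-x_1$ with brackets $\{x_k,z\}=2d_i,-2d_i,2d_i$. It becomes the block with word $(j,i,j)$ given by
\begin{equation}\label{move}
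\hat x=g(z)\,(x_2+z,\;x_1,\;x_2)\,g(z)^*=\bigl(x_2-\phi(-z),\;x_1+\phi(z),\;x_2-\phi(z)\bigr).
\end{equation}
This move is an involution and is its own mirror image. Moves of length $4$ and $6$ are recalled in Section \ref{sec:nsl}. Every move has the same shape: one adds combinations of differences within the block to its letters, and conjugates by dilogarithms of such combinations. Hence, if the bracket of an operator with the letters of the block depends only on their labels, it has the same brackets with the new letters. The shifts $x\mapsto x+\xi$ used below commute with moves for this reason.

\begin{Prop}\label{key}
Let $x$ be a chain whose word is a reduced word for $w_0$.
\begin{enumerate}
\item[(a)] Moves preserve $F_i(x)$, $R_i(x)$, $L_i(x)$ and $D(x)$.
\item[(b)] If the word ends with $i$, then $R_i(x)=e^{-x_N}$. If it begins with $i$, then $L_i(x)=e^{-x_1}$.
\item[(c)] $\{D(x),x_l\}=\al_{i_l}+w_0\al_{i_l}$, and $D(x^\vee)=D({}^\vee x)=-D(x)$.
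\item[(d)] Suppose the word begins with $j$, and $(y,x)$ is a chain in which $y$ has label $j$. Put $z=y-x_1$ and $\eta=x_1-D(x)_j$. Then $z$ commutes with $R_i(x)$ for $i\ne j^*$. Moreover $R_{j^*}(x)=A+e^\eta$, where $A\ge0$ commutes with $z$, and $\{\eta,z\}=2d_j$. The mirror statement holds for $L_i$, with bracket $-2d_j$.
\end{enumerate}
\end{Prop}

\begin{proof}
We prove (b) and (c) in all types. We prove (a) and (d) here for simply-laced $\g$, and in Section \ref{sec:nsl} otherwise. Mirror statements follow by symmetry.

(b) This holds for any word. Write $x=(x',x_N)$, so that $V(x)=V(x')\prod_kg(x_N-x_k)$. Conjugate $F_i(-x)$ by these factors, from right to left. By Lemma \ref{conj}, $g(x_N-x_k)$ turns $e^{-x_k}+e^{-x_N}$ into $e^{-x_N}$ and fixes the earlier terms. Finally $V(x')$ commutes with $x_N$.

(c) Sum \eqref{tele} with $\xi=\al_{i_l}$ over $k<l$, and subtract the sum over $k>l$. This gives the bracket. So $D(x)$ commutes with all differences, and hence with $V(\pm x)$.

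(a) Lemma \ref{conj} applied to \eqref{move} gives $e^{\hat x_2}=e^{x_1}+e^{x_3}$ and $e^{\hat x_1}+e^{\hat x_3}=e^{x_2}$. So $F_i$ is preserved. Also $\hat x_1+\hat x_2=x_2+x_3$ and $\hat x_2+\hat x_3=x_1+x_2$, so $D$ is preserved.

For the block alone, (b) gives $R_i=e^{-x_3}$, and the definition gives $R_j=g(z)e^{-x_2}g(z)^*=e^{-\hat x_3}$. Since the move is an involution, it preserves the pair $(R_i,R_j)$ of the block. The same is obvious for blocks of length two. Now write $x=(x',y,x'')$, where $y$ is the block. Then
\[
V(x)=V(x')\,\W(-x',y)\,\W(-x',x'')\,V(y)\,\W(-y,x'')\,V(x'').
\]
Moving $V(y)$ to the right, we get
\[
R_i(x)=\Ad\bigl(V(x')\W(-x',y)\W(-x',x'')\W(y^\vee,x'')V(x'')\bigr)\bigl(F_i(-x')+R_i(y)+F_i(-x'')\bigr).
\]
By Lemma \ref{W} this depends on $y$ only through the Feigin sums of $y$ and of $y^\vee$. Both are preserved.

(d) The operator $z$ commutes with $x_2,\dots,x_N$. Also $\{x_1,z\}=-2d_j$, and $x_1$ has coefficient $-1$ in $\eta$. This gives $\{\eta,z\}=2d_j$, in all types. We may apply any moves that avoid the first letter. If $i\neq j^*$, then $s_jw_0s_i$ has length $N-2$, so we can make the word end with $i$. Then $R_i=e^{-x_N}$ commutes with $z$.

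For $i=j^*$ we choose a special word. Suppose $w\ne1$ and $w\al_k=\al_j$. Pick $l$ with $w\al_l<0$, and write $w=w'u$ with $u\in\langle s_k,s_l\rangle$ and $w'\al_k,w'\al_l>0$. Since $w'u\al_k$ is simple, so is $u\al_k$. Thus either $k,l$ are orthogonal and $u=s_l$, or they are adjacent and $u=s_ks_l$. Repeat this with $w'$, starting from $w=s_jw_0$ and $k=j^*$. We obtain a reduced word beginning with $j$ in which moves carry the first letter to the end. Each move takes it from the first to the last place of a block, and its root $\beta$ remains $\al_j$.

We claim that when this letter is in position $k$,
\[
R_{j^*}=A+\exp\Bigl(x_k-\sum_{l\ge k}(\al_j,\beta_l)x_l\Bigr),
\]
where $A$ is a sum of exponentials of linear combinations of $x_{k+1},\dots,x_N$. For $k=N$ this is (b). Undoing a move of length two preserves the claim. For a move of length three, the coefficients $(\al_j,\beta_l)$ on the old block are $2,1,-1$. If $\xi$ is a combination of later letters, Lemma \ref{conj} gives
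\[
e^{-\hat x_3+\xi}=e^{-x_2+\xi}+e^{-x_1-x_2+x_3+\xi}.
\]
So the claim is again preserved. The case $k=1$ is (d).
\end{proof}

\section{Positive and induced representations}\label{sec:ind}

Fix a reduced word $(i_1,\dots,i_N)$ for $w_0$. Let $U_k,P_k$ be position and momentum operators on $L^2(\R^N)$ with $\{U_k,P_l\}=d_{i_k}\delta_{kl}$.

\begin{Def}\label{ind}
Let $\cV=L^2(\R^n)$ carry an $\h$-valued form $\La$ with commuting components, and a chain of forms $y=(y_1,\dots,y_m)$ with word $(j_1,\dots,j_m)$. Assume $\{\La,y_l\}=\al_{j_l}$. The Borel subalgebra acts on $\cV$ by $K_i=e^{-\La_i}$ and $f_i=F_i(y)$. On $\cH=L^2(\R^N)\ox\cV$ put
\[
\mu_k=\La+\sum_{l\le k}U_l\al_{i_l}^\vee,\qquad \ka=-\mu_N,\qquad a_k^\pm=P_k\pm\bigl((\mu_{k-1},\al_{i_k})+U_k\bigr),
\]
and $a^+=(a_N^+,\dots,a_1^+)$, $a^-=(a_1^-,\dots,a_N^-)$. The \emph{induced representation} $\pi_y$ is
\begin{equation}\label{pi}
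K_i=e^{\ka_i},\qquad f_i=F_i(a^+,y,a^-),\qquad e_i=L_i(a^++\ka)+R_i(a^--\ka).
\end{equation}
When $y$ is empty and $\La=\lambda$ is a scalar, this is the \emph{positive representation} $\cP_\lambda$.
\end{Def}

A direct computation shows that $(a^+,y,a^-)$ is a chain, and that $\{\ka,x\}=-\al_i$ for each of its letters $x$ with label $i$. The operator $\La$ commutes with $a^\pm$ and $\ka$. Iterating $\mu_{k-1}=s_{i_k}\mu_k+\frac12(a_k^+-a_k^-)\al_{i_k}^\vee$ gives
\begin{equation}\label{Lambda}
\La=-w_0\ka+\tfrac12(D^+-D^-),\qquad D^\pm=\sum_ka_k^\pm\beta_k^\vee.
\end{equation}
We may apply moves to $a^-$, and the mirror moves to $a^+$. We call the result a \emph{chart}. By Proposition \ref{key}, the bracket relations and the formulas \eqref{pi} and \eqref{Lambda} hold in every chart. There is a chart with any prescribed $i_1$, and one with any prescribed $i_N$.

\begin{Rem}
This is the representation of \cite{Ip1,Ip2}. In the notation used there, $U_k=\pi b_{i_k}u_k$, $P_k=2\pi b_{i_k}p_k$ and $(\La,\al_i)=2\pi b_i\lambda_i$. The formulas for $f_i$ and $K_i$ are then the same. If $i_N=i$, Proposition \ref{key}(b) gives $e_i=e^{U_N-P_N}+e^{-U_N-P_N}$, as in \cite{Ip1}. The two dilogarithms in the transformation $\Phi$ of \cite[Theorem 1.1]{Ip1} have arguments $a_3^\pm-a_1^\pm$, so $\Phi$ performs the move \eqref{move} on both halves.
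\end{Rem}

The operators $a^\pm\pm\ka$ and $a^\pm\mp\La$ act on $L^2(\R^N)$ alone. Hence so do $e_i$ and the operators $\gamma_i^\pm,\gamma_i$ defined by
\[
e^{\gamma_i^+}=R_i(a^+-\La),\qquad e^{\gamma_i^-}=L_i(a^-+\La),\qquad e^{\gamma_i}=e^{\gamma_i^+}+e^{\gamma_i^-}.
\]
Both $(a^--\ka,a^++\ka)$ and $(a^+-\La,a^-+\La)$ are chains. Twisting their halves gives chains $c$ and $\tilde c$ on $L^2(\R^N)$ with
\begin{equation}\label{c}
e_i=F_i(c),\qquad e^{\gamma_i}=F_i(\tilde c)\qquad\text{for all }i.
\end{equation}

\begin{Prop}\label{tensor}
Mark the operators of $\cP_\lambda$ with a prime. Then $\cP_\lambda\ox\cP_\mu$ is equivalent to the representation induced from $\cV=\cP_\lambda$, with $\La=\mu-\ka'$ and $y=(a'^+,a'^-)$.
\end{Prop}
\begin{proof}
Unprimed operators refer to $\cP_\mu$. Put $z_k=a_k^-+\log e'_{i_k}$ and
\[
\W=g(z_1)\cdots g(z_N)=\W(a^-,c').
\]
By Lemma \ref{W} and Proposition \ref{key}(a), $\W$ does not depend on the chart of either factor. It commutes with $\ka+\ka'$.

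To conjugate $\Delta e_i$, take $i_N=i$ and put $\zeta^\pm=-a_N^\pm\mp\ka_i$. Then $\Delta e_i=e^{\zeta^+}+e^{\zeta^-}+e^{\zeta^-+z_N}$. All the $z_k$ commute with $\zeta^\pm$, except that $\{\zeta^-,z_N\}=-2d_i$. Lemma \ref{conj} gives $\W(\Delta e_i)\W^*=e_i$.

Next, $\Delta f_j=F_j(a^+-\ka',a^--\ka')+f'_j$. We claim that the factors $g(z_N),\dots,g(z_1)$ replace the letters $a_k^--\ka'_{i_k}$ by $a_k^-+\ka'_{i_k}$, one at a time. Fix $k$, put $i=i_k$ and $a=a_k^-$, and choose a chart of $\cP_\lambda$ that ends with $i$. With $\zeta'^\pm=-a_N'^\pm\mp\ka_i'$ we have $\{\zeta'^-,\zeta'^+\}=2d_i$, so
\[
g(z_k)=g(a+\zeta'^-)\,g(a+\zeta'^+).
\]
Both arguments commute with $a_l^+-\ka'_{i_l}$ for all $l$, with $a_l^--\ka'_{i_l}$ for $l<k$, and with $a_l^-+\ka'_{i_l}$ for $l>k$. They also commute with all letters of $y$, except that $\{a_N'^\pm,a+\zeta'^\pm\}=\mp2d_i$. So $g(a+\zeta'^+)$ turns $e^{a_N'^+}+e^{a-\ka_i'}$ into $e^{a_N'^+}$. Then $g(a+\zeta'^-)$ turns $e^{a_N'^-}$ into $e^{a_N'^-}+e^{a+\ka'_i}$. This proves the claim. Therefore $\W(\Delta f_j)\W^*=F_j(a^+-\ka',y,a^-+\ka')$, which is \eqref{pi} for $\La=\mu-\ka'$.
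\end{proof}

\section{The Dehn twist}\label{sec:dehn}

Extend $y$ and its labels to infinite sequences by $y_{k+m}=y_k-2\La_{j_k}$ and $j_{k+m}=j_k$. Each window $y^{(k)}=(y_{k+1},\dots,y_{k+m})$ again satisfies Definition \ref{ind}. Put
\[
z_k=y_k-\La_{j_k}+\gamma_{j_k},\qquad Q_k=g(z_k)^*,\qquad T_k=Q_k\cdots Q_1.
\]

\begin{Prop}\label{rotate}
We have $T_k\,\pi_y\,T_k^*=\pi_{y^{(k)}}$.
\end{Prop}
\begin{proof}
It suffices to treat $k=1$. Put $j=j_1$ and use a chart with $i_1=j$. Set
\[
z^+=y_1-\La_j+\gamma_j^+=y_1-a_1^+,\qquad z^-=y_1-\La_j+\gamma_j^-=y_{m+1}-a_1^-.
\]
Then $\{z^+,z^-\}=2d_j$, so \eqref{exp} gives
\begin{equation}\label{split}
Q_1=g(z^-)^*g(z^+)^*.
\end{equation}
Both $z^\pm$ commute with $\ka$. The operator $z^+$ is the difference of two adjacent letters of $(a^+,y,a^-)$. So $g(z^+)^*$ turns $e^{a_1^+}+e^{y_1}$ into $e^{a_1^+}$ and fixes the other letters. Likewise $g(z^-)^*$ turns $e^{a_1^-}$ into $e^{y_{m+1}}+e^{a_1^-}$ and fixes the other letters. This proves the statement for $f_i$.

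For $e_i$, note that $z^\pm$ commutes with all letters of $a^\mp\mp\ka$. Apply Proposition \ref{key}(d) to the chain $(y_{m+1}-\ka_j,\,a^--\ka)$, and its mirror to $(a^++\ka,\,y_1+\ka_j)$. We see that $Q_1$ commutes with $e_i$ for $i\ne j^*$. We also get $e_{j^*}=A+e^{\eta^+}+e^{\eta^-}$, where $A$ commutes with $z^\pm$. By \eqref{tele},
\[
\eta^\pm=a_1^\pm-(D^\pm\mp w_0\ka)_j,\qquad \{\eta^\pm,z^\pm\}=\mp2d_j,\qquad\{\eta^\pm,z^\mp\}=0.
\]
By \eqref{Lambda}, $\eta^++z^+=\eta^-+z^-$. Thus $g(z^+)^*$ adds the term $e^{\eta^++z^+}$ to $e_{j^*}$, and $g(z^-)^*$ removes it.
\end{proof}

Let $\La^\parallel$ be the projection of $\La$ to the span of the $\al_{j_l}$, and put $S=\exp(-\ii|\La^\parallel|^2/\hbar)$. Then $S^*y_kS=y_{k+m}$. So the \emph{Dehn twist} $\tau=ST_m$ commutes with $\pi_y$, and
\begin{equation}\label{tau}
Q_{k+m}=S^*Q_kS,\qquad T_{nm}=S^{-n}\tau^n.
\end{equation}

The generators are conserved by this dynamics. We now show that they control $\La$ and $\gamma^\pm_j$. Call a self-adjoint operator $x$ \emph{tame} on a bounded set $\mathcal F\subset\cE$ if $\sup_{\psi\in\mathcal F}\|e^{\eps x}\psi\|<\infty$ for some $\eps>0$. Two rules apply.
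\begin{itemize}
\item If $e^x\le e^{x'}$ and $x'$ is tame, then $x$ is tame. This is the L\"owner--Heinz inequality.
\item Positive combinations of tame operators with scalar brackets are tame. Indeed, the Cauchy--Schwarz inequality gives $\|e^{\eps(x+x')}\psi\|^2\le\|e^{2\eps x}\psi\|\,\|e^{2\eps x'}\psi\|$.
\end{itemize}
Write $f_i^0=F_i(a^+,a^-)$.

\begin{Lem}\label{tame}
If all $\log e_i$, $\log f_i^0$ and $\pm\ka_i$ are tame on $\mathcal F$, then so are all $\pm\La_j$ and $\gamma_j^\pm$.
\end{Lem}
\begin{proof}
Work in any chart. Each $a_k^\pm$ is tame, since $e^{a_k^\pm}\le f^0_{i_k}$. So the letters of $x=a^--\ka$ are tame. The letters of $x^\vee$ are tame as well, since $e^{x_k^\vee}\le e_{i_k}$. By Proposition \ref{key}(c),
\[
-\sum_k(\rho,\beta_k^\vee)\,x_k=\sum_k(\rho,\beta_k^\vee)\,x_k^\vee,
\]
and all the coefficients $(\rho,\beta_k^\vee)$ are positive. Hence each $-x_k$ is tame, and so is $-a_k^-$. By symmetry $-a_k^+$ is tame. Now use \eqref{Lambda}, and the formula $\gamma_j^\pm=-a_1^\pm\pm\La_j$ in a chart with $i_1=j$.
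\end{proof}

\section{Asymptotic completeness}\label{sec:scat}

Let $\cH_+\subset\cH$ be the spectral subspace on which $\La_j>0$ for every label $j$ of $y$.

\begin{Thm}\label{AC}
The operators $T_k$ converge strongly to a unitary $T:\cH\to\cH_+$.
\end{Thm}

The proof is by induction on $m$. For $m=0$ there is nothing to prove.

\subsection{The wave operator}
\begin{Lem}\label{cook}
The limit $\Omega\chi=\lim_kT_k^*\chi$ exists for every $\chi\in\cH_+$.
\end{Lem}
\begin{proof}
By density we may take $\chi$ to be a Schwartz vector with compact spectral support for $\La$, on which all $\La_{j_l}\ge\delta>0$. It suffices to show that $\sum_k\|(Q_k-1)\chi\|<\infty$. Fix $l$ and put $j=j_l$, so that $z_{nm+l}=z_l-2n\La_j$. Realize $\La_j$ as multiplication by $\xi$ and $z_l$ as $-2\ii h\partial_\xi$. Then $\chi$ is a smooth, compactly supported, vector-valued function of $\xi$. In the spectral representation of $z_{nm+l}$ it becomes a constant multiple of
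\[
t\mapsto\int e^{-\ii(t\xi+n\xi^2)/2h}\chi(\xi)\,d\xi.
\]
For $t\ge-\delta n$ the phase is not stationary, and integration by parts gives the bound $O((n+|t|)^{-3})$. For $t\le-\delta n$, the function $g(t)-1$ is exponentially small in $n$. So the series converges.
\end{proof}

The map $\Omega:\cH_+\to\cH$ is an isometry, and we must show that it is onto. This suffices: $T_k\Omega\chi\to\chi$ for $\chi\in\cH_+$, so we can take $T=\Omega^*$.

\subsection{Trajectories}
Fix $s\in\{1,\dots,m\}$ and put
\[
j=j_s,\qquad p=-2\La_j,\qquad x(t)=y_s+tp.
\]
For $k=nm+l$ with $1\le l\le m$ we have $\{x(t),z_k\}=\{y_s,y_l\}+(2n+1-2t)(\al_j,\al_{j_l})$. Give $Q_k$ the \emph{time} $n$, $n+\frac12$ or $n+1$, according as $l<s$, $l=s$ or $l>s$. These times are nondecreasing in $k$, and \emph{each $Q_k$ commutes with $x(t)$ at its own time $t$}.

Let $T(t)$ be the product of the $Q_k$ with time at most $t$. Let $T'(t)$ be the same product without the factors $k\equiv s\pmod m$. The operators $T'(t)$ belong to the chain obtained by deleting $y_s$, so the induction hypothesis applies to them.

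Fix $\psi\in\cE$. Its \emph{trajectories} are $\psi(t)=T(t)\psi$ and, for each $t_0\ge1$,
\[
\chi(t)=T'(t)T'(t_0)^*\psi(t_0),\qquad t\ge t_0.
\]
Constants $C$ below may depend on $\psi$, but not on $t_0$.

By Proposition \ref{rotate}, for small $\eps$ the norms of $e_i^\eps$, $K_i^{\pm\eps}$ and $f_i^\eps$ are conserved along each trajectory, where $f_i$ is taken in the current window. Deleting letters decreases $f_i$, and always $f_i\ge f_i^0$. So Lemma \ref{tame} applies to the set of all values of all these trajectories, including values between simultaneous factors. Thus $\pm\La_i$ and $\gamma_i^\pm$ are tame on this set.

By \eqref{kick}, $Q_k^*(\rho,\La)Q_k=(\rho,\La)+\frac12\phi(z_k)$. The expectation of $(\rho,\La)$ is bounded and $\phi>0$. Therefore every trajectory $\xi$ satisfies
\begin{equation}\label{E1}
\sum_k\|\phi(z_k)^{1/2}\xi_k\|^2\le C.
\end{equation}
Here $k$ runs over the factors applied, and $\xi_k$ is the vector to which $Q_k$ is applied. For every $\eps>0$ we have $|g-1|^2\le\eps+C_\eps\phi$. Hence, first on $\cE$ and then by density,
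\begin{equation}\label{escape}
\|(Q_k-1)T_{k-1}\psi\|\to0\qquad\text{for all }\psi\in\cH.
\end{equation}

\subsection{A propagation estimate}
For $t\ge1$ put $v=x(t)/t$ and $w=p-v=-y_s/t$. Then $\dot v=w/t$ and $\dot w=-w/t$, and $[w,v]$ is a scalar of size $O(1/t)$. Let $J$ be a real function that is either in $C_c^\infty(\R)$ or equal to $J_0(v)=\sqrt{1+v^2}$. Write $A\circ B=\frac12(AB+BA)$, and put
\[
\Theta_J(t)=\frac{d}{dt}\bigl(tJ(v)\bigr)=J(v)-vJ'(v)+J'(v)\circ p.
\]
Then $\|\Theta_J\xi\|\le C(\|\xi\|+\|p\xi\|)$, so $\Theta_J$ is bounded along trajectories. Differentiating, and using \eqref{kick} at the time of $Q_k$, we find
\begin{align}
\dot\Theta_J&=t^{-1}(J''(v)\circ w)\circ w=t^{-1}\,wJ''(v)w+O(t^{-3}),\label{flow}\\
Q_k^*\Theta_JQ_k-\Theta_J&=-(\al_j,\al_{j_k}^\vee)\,J'(v)\,\phi(z_k).\label{jump}
\end{align}
The error in \eqref{flow} is in operator norm. The two factors in \eqref{jump} commute.

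Take $J=J_0$ and follow the expectation of $\Theta_J$ along a trajectory $\xi$. It is bounded, and its jumps are summable by \eqref{E1}. Hence
\begin{equation}\label{E2}
\int\|J_0''(v)^{1/2}w\,\xi(t)\|^2\,\frac{dt}t\le C.
\end{equation}

\begin{Lem}\label{neg}
If $J\in C_c^\infty(-\infty,0)$ is real, then for all $\psi\in\cH$,
\[
\limsup_{t\to\infty}|\ip{\psi(t)}{J(v)\psi(t)}|\le\|J\|_\infty\,\|\psi\|\,\|\Omega^*\psi\|.
\]
\end{Lem}
\begin{proof}
By density we may assume $\psi\in\cE$. Let $J$ be supported in $(-\infty,-\delta]$, and put $u(t)=\ip{\chi(t)}{\Theta_J\psi(t)}$ for $t\ge t_0$. We claim that the total variation of $u$ on $[t_0,\infty)$ tends to $0$ as $t_0\to\infty$. There are three contributions.

Between jumps use \eqref{flow}, the bound $|J''|\le CJ_0''$, and the Cauchy--Schwarz inequality. Up to $O(t_0^{-2})$, the variation is bounded by the geometric mean of the integrals \eqref{E2} for $\chi$ and $\psi$ over $[t_0,\infty)$. The first is bounded and the second tends to $0$.

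The factors common to both trajectories are handled in the same way, by \eqref{jump} and \eqref{E1}.

Finally, a factor with $k\equiv s$ acts on $\psi(t)$ only. It changes $u$ by $\ip{\Theta_J\chi(t)}{(Q_k-1)\psi_k}$. The vector $\Theta_J\chi(t)$ has bounded norm and spectral support in $x(t)\le-\delta t$. By \eqref{split}, $Q_k$ is the product of the two unitaries $g(x(t)+\gamma_j^\pm)^*$, and $\gamma_j^\pm$ commute with $x(t)$. Since $|g(z)-1|\le Ce^{\eps z}$ for small $\eps$, the change in $u$ is at most
\[
Ce^{-\eps\delta t}\sum_\pm\|e^{\eps\gamma_j^\pm}\psi_k\|\le Ce^{-\eps\delta t}.
\]
This proves the claim.

By induction, $\chi(t)$ converges to a vector $\chi_\infty$ of norm $\|\psi\|$, on which $\La_i>0$ for the labels of the remaining letters. Since $\pm p$ is tame, also $p\chi(t)\to p\chi_\infty$. Moreover $v\to p$ in the strong resolvent sense. Hence $\Theta_J\chi(t)\to J(p)\chi_\infty$. This vector lies in $\cH_+$, because $J(p)$ imposes $\La_j>0$. So $u(t)\to\ip{\Omega J(p)\chi_\infty}{\psi}$, and by the claim
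\[
\limsup_{t_0\to\infty}|u(t_0)|\le\|J\|_\infty\|\psi\|\,\|\Omega^*\psi\|.
\]
The function $t\ip{\psi(t)}{J(v)\psi(t)}$ is continuous, because each $Q_k$ commutes with $v$ at its time. Its derivative at $t=t_0$ is $u(t_0)$, except at the jump times. Integrating proves the lemma.
\end{proof}

\subsection{End of the proof}
We first record two bounds for $\psi\in\cE$. The norm $\|x(t)\psi(t)\|$ has no jumps and grows at rate at most $\|p\psi(t)\|$, so $\|v\psi(t)\|\le C$. Also, $x(t)$ differs by a bounded multiple of $p$ from a letter of the current window, whose exponential is at most $f_j$. So $\|e^{\eps x(t)}\psi(t)\|\le C$ for some $\eps>0$. By density, for every $\psi\in\cH$ the distribution of $v$ in the state $\psi(t)$ is tight as $t\to\infty$, and its mass on $[\delta,\infty)$ tends to $0$ for each $\delta>0$.

Let $\mathsf M(u)=\limsup_{A\to\infty}(\log A)^{-1}\int_1^Au(t)\,dt/t$. Take $J\in C_c^\infty(-\delta,\delta)$ with $0\le J\le1$ and $J=1$ near $0$. Then
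\[
pJ(v)=vJ(v)+J(v)w+O(1/t).
\]
By \eqref{E2}, first for $\psi\in\cE$ and then for all $\psi\in\cH$,
\begin{equation}\label{mean}
\mathsf M\bigl(\|\min(1,|p|)\,J(v)\psi(t)\|\bigr)\le\delta\|\psi\|.
\end{equation}

Now let $\psi$ be orthogonal to the range of $\Omega$. By Lemma \ref{neg} and the first paragraph, $(1-J(v))\psi(t)\to0$. Since $\delta$ is arbitrary, \eqref{mean} gives
\[
\mathsf M\bigl(\|\min(1,|\La_j|)\psi(t)\|\bigr)=0.
\]
By \eqref{escape} we may replace $\psi(t)$ here by $T_{nm}\psi$ with $n=\lfloor t\rfloor$, which does not depend on $s$. So there is one sequence $n\to\infty$ along which $\min(1,|\La_j|)T_{nm}\psi\to0$ for all labels $j$ of $y$. Along it $(S-1)T_{nm}\psi\to0$. By \eqref{tau} and \eqref{escape},
\[
\|(\tau-1)\psi\|=\|ST_{(n+1)m}\psi-T_{nm}\psi\|\to0.
\]
Thus $\tau\psi=\psi$. Using \eqref{tau} and \eqref{escape} once more,
\[
\|(Q_1-1)\psi\|=\|(Q_{nm+1}-1)T_{nm}\psi\|\to0,
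\]
so $Q_1\psi=\psi$. But $z_1$ has continuous spectrum, since $\{\La_{j_1},z_1\}\ne0$, and $\theta$ is strictly increasing. So $Q_1=e^{-\ii\theta(z_1)}$ has no eigenvectors, and $\psi=0$. This proves Theorem \ref{AC}.\qed

\section{Tensor products and the regular representation}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{ThmInd}]
By Proposition \ref{rotate}, $T_k$ commutes with $e_i$ and $K_i$, and $T_kf_iT_k^*=F_i(a^+,y^{(k)},a^-)$. Let $a$ be the last letter of $a^+$ with label $i$. By Lemma \ref{conj},
\[
F_i(a^+,y^{(k)},a^-)=V_kf_i^0V_k^*,\qquad V_k=\prod_{k<l\le k+m,\ j_l=i}g(y_l-a).
\]
If $j_l=i$, then $(y_{l+nm}-a)/n\to-2\La_i$ in the strong resolvent sense. Hence $V_k^{\pm1}\to1$ strongly on $\cH_+$. The operators $e_i,f_i^0,K_i$ commute with $\La$, so they are reduced by $\cH_+$. Theorem \ref{AC} now gives, for real $t$,
\[
Tf_i^{\ii t}=(f_i^0)^{\ii t}\,T,\qquad Te_i^{\ii t}=e_i^{\ii t}\,T,\qquad TK_i^{\ii t}=K_i^{\ii t}\,T.
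\]
If every label occurs in $y$, the Weyl relations give $\cV=L^2(\h)\ox\mathcal K$. Then $\cH_+=\int^\oplus_\cC L^2(\R^N)\ox\mathcal K\,d\nu$, and $e_i,f_i^0,K_i$ act on the fibre over $\La=\nu$ as in $\cP_\nu\ox1$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Apply Theorem \ref{ThmInd} to the induced representation of Proposition \ref{tensor}. The components of $\La=\mu-\ka'$ are $r$ affine functions of $U_1',\dots,U_N'$ with independent linear parts. Hence $\mathcal K=L^2(\R^{N-r})$.
\end{proof}

We turn to the regular representation. Write a totally positive element of the group as $u_-tu_+$. Under right translation, a positive simple root vector acts on $u_+$. A negative one acts on $u_+$ as in the principal series, with the parameter replaced by derivatives in $t$. It also contributes $\al_i(t)^{-1}$ times the derivative in the Lusztig coordinate of $u_-$ that is adjacent to $t$. Transposition exchanges left and right translations. The quantization rule of \cite[Section 3]{Ip1} therefore leads to the following definition.

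\begin{Def}\label{regular}
Let $L^2(G_q^+)=L^2(\R^N)\ox L^2(\h)\ox L^2(\R^N)$, and mark operators on the outer factors by $(1)$ and $(2)$. On $L^2(\h)$ let $\La$ be the position operator and $X$ the momentum operator with $\{\La,X_j\}=\al_j$. The first regular action is
\[
e_i^{(1)},\qquad f_i^{0,(1)}+e^{X_i+\gamma_i^{(2)}},\qquad K_i^{(1)},
\]
where $f_i^0$ and $K_i$ are formed with the operator $\La$. The second regular action is its conjugate by the flip of the two outer factors.
\end{Def}

\begin{proof}[Proof of Theorem \ref{ThmPW}]
By \eqref{c}, the first action is $\pi_y$ for the chain $y=\tilde c^{(2)}+X$. This is a chain of forms up to a unitary acting on the last factor. So $T$ carries the first action to $\int_\cC^\oplus\cP_\nu\ox1\,d\nu$. By Lemma \ref{W},
\[
T_m^*=\prod_{j_k=j_l}g\bigl(\tilde c_k^{(1)}+\tilde c_l^{(2)}+X_{j_k}-\La_{j_k}\bigr).
\]
This product commutes with the flip, and so does $S$. By \eqref{tau}, so does $T$. Hence $T$ carries the second action to $\int_\cC^\oplus1\ox\cP_\nu\,d\nu$.
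\end{proof}

\section{The non-simply-laced types}\label{sec:nsl}

It remains to prove Proposition \ref{key}(a) and (d) in types $B,C,F,G$. In these types $w_0=-1$ and $j^*=j$.

For any word, call the differences between successive letters with the same label the \emph{coordinates} of the chain. They are the logarithms of the mutable cluster Poisson variables of the seed attached to the word \cite{FG1,SW}. The first letter with each label serves as a frozen variable. Quantum mutation at a coordinate $z$ with label $i$ sends $z$ to $-z$, and any other variable $u$ to
\[
\Ad g(z)\bigl(u+\max(0,\{z,u\}/2d_i)\,z\bigr).
\]
Classical mutation is obtained from this and \eqref{kick} by replacing $\phi(z)$ with $\log(1+e^z)$. We use four known results.

\begin{enumerate}
\item[(C1)] For a block of length $4$ or $6$, Lusztig's change of factorization parameters is a sequence of classical mutations at coordinates inside the block, followed by a relabelling \cite{FG1}. The corresponding quantum sequence is the \emph{move}. It is the change of words used for $\cP_\lambda$ in \cite{Ip2,Ip3}. The move \eqref{move} is a single mutation.
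\item[(C2)] For any word, the factors of $V(x)$ in lexicographic order are those of a maximal green sequence \cite[Section 4.1]{SW}. So on coordinates, $x\mapsto x^\vee$ is the Donaldson--Thomas transformation. Classically this transformation commutes with mutations \cite{GS1,SW}.
\item[(C3)] For a reduced word of $w_0$, the coordinates parametrize triples of flags. The classical Donaldson--Thomas transformation is the cyclic rotation of the flags composed with the involution given by $-w_0$ \cite{GS2}. So its cube is the identity when $w_0=-1$.
\item[(C4)] Two sequences of mutations and relabellings that induce the same classical transformation of the coordinates induce the same transformation of the self-adjoint operators \cite{FG2}; see also \cite{Na,GS2}.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{key}(a)]
Let $y$ be the block. The move has the form $\hat y=\Psi y'\Psi^*$, where $y'$ is a chain that is linear in $y$ and $\Psi$ is a function of the coordinates of $y$. The differences of $y'$ and of $y$ have the same span. By Proposition \ref{key}(c) in rank two, $D(y')$ commutes with them. So $D(\hat y)=D(y')$, both for operators and classically. Classically $D(\hat y)=D(y)$, because for a fundamental weight $\omega$ the monomial $e^{(\omega,D)}$ is a generalized minor of the factorized element \cite{BZ}. Hence $D(y')=D(y)$, and the move preserves $D$.

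For $F_i$, adjoin two letters $u_0,u_1$ with label $i$ so that $(u_0,u_1,y)$ is a chain. This is possible after tensoring with $L^2(\h)$ and shifting $y$ by the position operator, which does not affect the assertion. Put $u=\log F_i(u_1,y)$. By Lemma \ref{W},
\[
V(u_0,u_1,y)=g(u-u_0)\,V(u_1,y),\qquad V(u_1,y)=g(\log F_i(y)-u_1)\,V(y).
\]
So $\Ad V(u_1,y)$ fixes $u_0$ and sends $u_1$ to $u$. It follows that $u_1^\vee-u_0^\vee=u_0-u$. A move on the block does not change the first two letters, and by (C2) and (C4) it commutes with the twist on coordinates. Hence
\[
e^{u_1}+F_i(y)=e^{u_1}+F_i(\hat y).
\]
Replace $u_1$ by $u_1-t$ and let $t\to\infty$. By Lemma \ref{conj} the two sides converge to $F_i(y)$ and $F_i(\hat y)$ in the strong resolvent sense. So moves preserve $F_i$.

Finally let $x$ have a reduced word of $w_0$. By \eqref{tele}, $D(x+\xi)=D(x)+2\xi$. So $x$ is determined by its coordinates together with $D(x)$. By (C2), (C4) and Proposition \ref{key}(c), moves therefore commute with $x\mapsto x^\vee$, and so with its inverse. The invariance of $R_i$ and $L_i$ follows from that of $F_i$.
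\end{proof}

\begin{proof}[Proof of Proposition \ref{key}(d)]
By Proposition \ref{key}(c), $D=D(x)$ commutes with all letters. By (C3) and (C4), $x^{\vee\vee\vee}$ has the same coordinates as $x$, and $D(x^{\vee\vee\vee})=-D$. Hence $x^{\vee\vee\vee}=x-D$. Apply moves to $x^\vee$ to obtain a chain $c$ whose word ends with $j$. By (a) and (b),
\[
e^{-c_N}=R_j(x^\vee)=F_j(x^{\vee\vee})=L_j(x-D)=e^{-x_1+D_j}.
\]
Thus $c_N=\eta$, and $R_i(x)=F_i(c)$ for all $i$. Let $k<N$, and let $c_k$ have label $i$. Then $\{y,c_k\}=-(\al_j,\al_i)=\{c_N,c_k\}$. So $z=y-c_N-D_j$ commutes with $c_k$. This proves (d), with $A$ the sum of the terms of $F_j(c)$ other than $e^{c_N}$. The mirror statement is proved in the same way, with the two twists interchanged.
\end{proof}

\begin{thebibliography}{DSSV}
\bibitem[Be]{Be} A. Berenstein, \emph{Group-like elements in quantum groups, and Feigin's conjecture}, arXiv:q-alg/9605016.
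\bibitem[BZ]{BZ} A. Berenstein, A. Zelevinsky, \emph{Total positivity in Schubert varieties}, Comment. Math. Helv. 72 (1997).
\bibitem[DG]{DG} J. Derezi\'nski, C. G\'erard, \emph{Scattering theory of classical and quantum $N$-particle systems}, Springer, 1997.
\bibitem[DJM]{DJM} K. De Commer, G. Janssens, W. Malfait, \emph{Haar measure for totally positive split real semisimple quantum groups of classical type}, arXiv:2610.13213.
\bibitem[DSSV]{DSSV} K. De Commer, G. Schrader, A. Shapiro, C. Voigt, \emph{Quantum $SL^+(N,\R)$ as a locally compact quantum group}, arXiv:2512.21579.
\bibitem[FKV]{FKV} L. Faddeev, R. Kashaev, A. Volkov, \emph{Strongly coupled quantum discrete Liouville theory I}, Comm. Math. Phys. 219 (2001).
\bibitem[FG1]{FG1} V. Fock, A. Goncharov, \emph{Cluster $\mathcal X$-varieties, amalgamation, and Poisson--Lie groups}, Progr. Math. 253, Birkh\"auser, 2006.
\bibitem[FG2]{FG2} V. Fock, A. Goncharov, \emph{The quantum dilogarithm and representations of quantum cluster varieties}, Invent. Math. 175 (2009).
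\bibitem[FI]{FI} I. Frenkel, I. Ip, \emph{Positive representations of split real quantum groups and future perspectives}, Int. Math. Res. Not. (2014), arXiv:1111.1033.
\bibitem[GS1]{GS1} A. Goncharov, L. Shen, \emph{Donaldson--Thomas transformations of moduli spaces of $G$-local systems}, Adv. Math. 327 (2018).
\bibitem[GS2]{GS2} A. Goncharov, L. Shen, \emph{Quantum geometry of moduli spaces of local systems and representation theory}, arXiv:1904.10491.
\bibitem[Gr]{Gr} G. M. Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. 132 (1990).
\bibitem[Ip1]{Ip1} I. Ip, \emph{Positive representations of split real simply-laced quantum groups}, Publ. Res. Inst. Math. Sci. 56 (2020), arXiv:1203.2018.
\bibitem[Ip2]{Ip2} I. Ip, \emph{Positive representations of non-simply-laced split real quantum groups}, J. Algebra 425 (2015), arXiv:1205.2940.
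\bibitem[Ip3]{Ip3} I. Ip, \emph{Cluster realization of $\cU_q(\g)$ and factorizations of the universal $R$-matrix}, Selecta Math. 24 (2018), arXiv:1612.05641.
\bibitem[Ip4]{Ip4} I. Ip, \emph{Representation of the quantum plane, its quantum double, and harmonic analysis on $GL_q^+(2,\R)$}, Selecta Math. 19 (2013).
\bibitem[IT]{IT} I. Ip, H. Tan, \emph{On the strong irreducibility of positive representations}, arXiv:2612.16352.
\bibitem[Ka]{Ka} R. Kashaev, \emph{On the spectrum of Dehn twists in quantum Teichm\"uller theory}, arXiv:math/0008148.
\bibitem[La]{La} R. Lavine, \emph{Commutators and scattering theory I: repulsive interactions}, Comm. Math. Phys. 20 (1971).
\bibitem[Na]{Na} T. Nakanishi, \emph{Synchronicity phenomenon in cluster patterns}, J. London Math. Soc. 103 (2021).
\bibitem[PT]{PT} B. Ponsot, J. Teschner, \emph{Clebsch--Gordan and Racah--Wigner coefficients for a continuous series of representations of $\cU_q(\mathfrak{sl}(2,\R))$}, Comm. Math. Phys. 224 (2001).
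\bibitem[SS1]{SS1} G. Schrader, A. Shapiro, \emph{Continuous tensor categories from quantum groups I: algebraic aspects}, arXiv:1708.08107.
\bibitem[SS2]{SS2} G. Schrader, A. Shapiro, \emph{On $b$-Whittaker functions}, arXiv:1806.00747.
\bibitem[SW]{SW} L. Shen, D. Weng, \emph{Cluster structures on double Bott--Samelson cells}, Forum Math. Sigma 9 (2021), arXiv:1904.07992.
\bibitem[Wo]{Wo} S. L. Woronowicz, \emph{Quantum exponential function}, Rev. Math. Phys. 12 (2000).
\end{thebibliography}
\end{document}
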